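\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=cyan,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fg}{\mathfrak{g}}

\title[Subgroups of hyperbolic groups and non-QI-embeddings]{Subgroups of hyperbolic groups, finiteness properties and non-QI-embeddings into linear groups}
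\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
We prove that every cocompact lattice in $\Sp(N,1)$, $N\geq 4$, contains a hyperbolic subgroup, and for each $2\leq m\leq N-1$ a subgroup of type $\cF_{m-1}$ and not $\cF_m$, none of whose linear representations over a local field is a quasi-isometric embedding. This replaces the ambient ${\rm CAT}(0)$ group in a theorem of Llosa Isenrich and Tsouvalas by a hyperbolic group and answers a question of theirs. It also shows that there is a linear hyperbolic group which has no Anosov representation.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated linear group has a word metric, and it also inherits a geometry from each of its representations over a local field. For many negatively curved groups some representation makes the two agree up to quasi-isometry. This holds for convex cocompact subgroups of rank one Lie groups, more generally for Anosov groups \cite{GW12}, and hence for cubulated hyperbolic groups \cite{DFWZ}. Tsouvalas \cite{Tso22} showed that it can fail for finitely presented subgroups of linear ${\rm CAT}(0)$ groups. Llosa Isenrich and Tsouvalas \cite[Theorem 1.1]{LIT} then found such subgroups of type $\cF_{m-1}$ and not $\cF_m$ for arbitrary $m$, inside ${\rm CAT}(0)$ groups which do embed quasi-isometrically in a linear group.

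These examples are built from fibre products and direct products, and they contain $\Z^2$. In \cite[Section 4]{LIT} it is asked whether there are examples for every $m$ whose abelian subgroups have rank at most two, or even one. An example of rank one is given there, but it is not finitely presented. We show that the ambient group can always be hyperbolic, and that the subgroup can be hyperbolic too. Below, $\mu$ is the Cartan projection and $|\cdot|_L$ is a word length on $L$.

\begin{theorem}\label{thm:main}
Let $N\geq 4$ and let $G<\Sp(N,1)$ be any cocompact lattice. For every $m\in\{2,\ldots,N-1\}\cup\{\infty\}$ there is a torsion-free subgroup $L<G$ such that:
\begin{enumerate}
\item $L$ is of type $\cF_{m-1}$ and not $\cF_m$ if $m<\infty$, and $L$ is hyperbolic if $m=\infty$;
\item no representation of $L$ over a local field is a quasi-isometric embedding. More precisely, there is a sequence $(w_n)$ in $L$ with $|w_n|_L\to\infty$ such that, for every local field $k$, every $d$ and every $\rho:L\to\GL_d(k)$,
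\[
\big\|\mu(\rho(w_n))\big\|=O\big(\log|w_n|_L\big);
\]
\item $L$ has a faithful irreducible representation into $\GL_{2N+2}(\C)$ which is not the restriction of a representation of $G$.
\end{enumerate}
\end{theorem}

The group $G$ is hyperbolic, acts geometrically on a ${\rm CAT}(-1)$ space and is quasi-isometrically embedded in $\GL_{2N+2}(\C)$. Since $N$ is arbitrary, Theorem \ref{thm:main} gives all four conclusions of \cite[Theorem 1.1]{LIT} for every $m\geq2$, with all abelian subgroups of $L$ cyclic. (For $m=1$ there is no word metric on $L$.) The estimate in (2) is also stronger: the bound in \cite{LIT} is $O(|w_n|^{1-1/(2d+3)})$, along a sequence depending on $d$. For our groups the logarithm is optimal, see Remark \ref{rmk:sharp}.

Anosov representations are quasi-isometric embeddings, so the case $m=\infty$ has the following consequence.

\begin{corollary}\label{cor:anosov}
There is a torsion-free hyperbolic group which embeds in $\GL_{40}(\Z)$, embeds discretely in $\Sp(4,1)$, and has no Anosov representation into any semisimple Lie group.
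\end{corollary}

Whether every linear hyperbolic group is Anosov goes back to \cite[Remark 3.6]{BPS19} and is recorded as open in \cite{DT26}. The closest earlier result that we know is due to Tholozan and Tsouvalas \cite{TT}, who constructed linear hyperbolic groups with no discrete faithful representation into a Lie group of rank one.

We deduce Theorem \ref{thm:main} from a general construction, which enlarges a distorted subgroup to a group whose distortion is visible in every representation.

\begin{theorem}\label{thm:engine}
Let $N\geq4$, let $G<\Sp(N,1)$ be a cocompact lattice, and let $F_0<G$ be an infinite finitely generated subgroup contained in a conjugate of $\Sp(N-1,1)$. There are a finite index subgroup $F<F_0$ and a torsion-free group $L$, with $F<L<G$, such that:
\begin{enumerate}
\item $L$ retracts onto $F$ and is hyperbolic relative to finitely many subgroups, each isomorphic to a finite index subgroup of $F$;
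\item if $F_0$ is distorted in $G$, then no representation of $L$ over a local field is a quasi-isometric embedding.
\end{enumerate}
\end{theorem}

For $F_0$ we take the fibre of a fibred hyperbolic $3$-manifold \cite{Ago13}, or one of the subgroups of complex hyperbolic lattices found by Llosa Isenrich and Py \cite{LIP24}. We place a connected $F$-invariant arrangement of hyperplanes in quaternionic hyperbolic space, and $L$ contains $F$ together with a lattice acting on each hyperplane. Given a representation $\rho$ of $L$, the superrigidity theorems of Corlette \cite{Cor92} and Gromov--Schoen \cite{GS92} make $\rho$ virtually algebraic on each of these lattices. The hyperplanes overlap so much that the algebraic representations glue to a single representation $\tau$ of the ambient algebraic group. We cannot control $\rho$ on $F$ itself, but $\rho$ and $\tau$ agree on $fcf^{-1}$ for all $f\in F$ and all $c$ deep in one of the lattices. These elements inherit the distortion of $F$.

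Superrigidity was used to constrain representations of hyperbolic groups in \cite{Kap05,CST19,TT}, and to build non-arithmetic superrigid groups in \cite{BL00}. Chatterji and Venkataramana \cite{CV} extend representations of a discrete group from a lattice in a smaller Lie group, and our gluing is an elementary argument of Curtis--Tits type. The conjugates $fcf^{-1}$ play the role of the commutators in \cite{Tso22}. To control the finiteness properties of $L$ we prove a combination theorem in the spirit of Gitik \cite{Git99} and Baker--Cooper \cite{BC08}, using congruences to separate hyperplanes as in \cite{Mil76,BHW11}.

\subsection*{Structure} Section \ref{sec:background} collects background and auxiliary results. In Section \ref{sec:arr} we construct the arrangement and glue representations along it. Section \ref{sec:comb} contains the combination theorem. In Section \ref{sec:proofs} we prove the results stated above and discuss their limits.

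\section{Background and preliminary results}\label{sec:background}

Throughout, $N\geq4$.

\subsection{Cartan projections and relative hyperbolicity}
For a local field $k$ and $g\in\GL_d(k)$, the \emph{Cartan projection} $\mu(g)\in\R^d$ is the non-increasing list of logarithms of the singular values of $g$. Its Euclidean norm is subadditive. Hence every representation $\rho:H\to\GL_d(k)$ of a finitely generated group satisfies
\begin{equation}\label{eq:upper}
\|\mu(\rho(g))\|\leq C_\rho|g|_H\qquad(g\in H).
\end{equation}
It is a \emph{quasi-isometric embedding} if also $|g|_H\leq C\|\mu(\rho(g))\|+C$ for some $C$.

A group is of \emph{type $\cF_n$} if it has a classifying space with finite $n$-skeleton. This property is shared by a group and its finite index subgroups. A graph is \emph{fine} if each edge lies in only finitely many embedded circuits of each length. Suppose that $L$ acts on a connected fine hyperbolic graph with finitely many orbits of edges, finite edge stabilisers and finitely generated vertex stabilisers. Then $L$ is finitely generated and \emph{hyperbolic relative to} representatives of the infinite vertex stabilisers. This is Bowditch's definition \cite{Bow12}, and it is equivalent to Osin's \cite{Hru10}.

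\begin{proposition}\label{prop:relhyp}
Let $L$ be hyperbolic relative to finitely generated subgroups $P_1,\ldots,P_s$.
\begin{enumerate}
\item $L$ is of type $\cF_n$ if and only if all $P_i$ are.
\item If all $P_i$ are hyperbolic, so is $L$.
\item There is $C$ such that $|f|_L\leq C\big(|fcf^{-1}|_L+|c|_L\big)$ for all $f\in P_1$ and $c\in L\smallsetminus P_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is the main theorem of \cite{Pat}, and (2) is \cite[Corollary 2.41]{Osi06}. By \cite[Lemma 2.27]{Osi06}, an isolated peripheral component of a cycle in the relative Cayley graph represents an element whose word length is at most a constant times the length of the cycle. Consider the cycle made of the two $P_1$-edges $f$ and $f^{-1}$ and of shortest words for $c$ and $fcf^{-1}$ in a finite generating set. The two edges lie in the distinct cosets $P_1$ and $fcP_1$, so they are isolated. This gives (3).
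\end{proof}

\subsection{Quaternionic hyperbolic space}
Let $h$ be a Hermitian form of signature $(N,1)$ on the right vector space $\mathbb{H}^{N+1}$, and let $X$ be the space of negative lines. We represent points of $X$ by vectors with $h(x,x)=-1$. The metric given by $\cosh\dd(x,y)=|h(x,y)|$ is ${\rm CAT}(-1)$. A positive vector $v$ defines the convex \emph{hyperplane} $Y_v=\{x\in X: h(x,v)=0\}$, with nearest point projection $p_v$. If $\Pi$ is a positive definite subspace, then $\sinh\dd(x,X\cap\Pi^\perp)$ is the norm of the $\Pi$-component of $x$. Two hyperplanes $Y_v,Y_w$ meet if and only if the span of $v,w$ is positive definite, and they are at positive distance if and only if it has signature $(1,1)$.

\begin{lemma}\label{lem:geom}
Let $h(v,v)=h(w,w)=1$.
\begin{enumerate}
\item If $Y_v$ and $Y_w$ meet a common ball of radius $R$, then $|h(v,w)|\leq\cosh 2R$.
\item If $Y_v\cap Y_w\neq\emptyset$, there is $C=C(v,w)$ with $\dd(y,Y_v\cap Y_w)\leq\dd(y,Y_w)+C$ for all $y\in Y_v$.
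\item Let $\delta=\dd(Y_v,Y_w)>0$, and let $a\in Y_v$ and $a'\in Y_w$ be the ends of the common perpendicular. For $y\in Y_v$,
\[
\dd(y,a)\leq\dd(y,Y_w)-\log\sinh\delta\quad\text{and}\quad\cosh\dd(p_w(y),a')\leq\coth\delta.
\]
\item If $y,y'\in X$ and $\dd(p_w(y),p_w(y'))\geq2$, then $\dd(y,Y_w)\leq\dd(y,y')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x$ be the centre of the ball. The components of $v$ and $w$ along $x$ have size at most $\sinh R$, and those in $x^\perp$ have size at most $\cosh R$.

(2) Let $\Pi$ be the span of $v,w$. The norm of the $\Pi$-component of $y$ is at most a constant times $|h(y,v)|+|h(y,w)|=\sinh\dd(y,Y_w)$.

(3) We may assume $v=w\cosh\delta+a'\sinh\delta$ and $a=a'\cosh\delta+w\sinh\delta$. Then $y=a\lambda+y''$ with $y''\perp a',w$ and $|\lambda|=\cosh\dd(y,a)$. Both claims follow from
\[
\sinh\dd(y,Y_w)=|\lambda|\sinh\delta,\qquad\cosh\dd(p_w(y),a')=\frac{|\lambda|\cosh\delta}{\sqrt{1+|\lambda|^2\sinh^2\delta}}.
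\]

(4) Put $s=\dd(y,Y_w)$ and $s'=\dd(y',Y_w)$. Splitting $y$ and $y'$ along $w$ and $w^\perp$ gives
\[
\cosh\dd(y,y')\geq\cosh s\cosh s'\cosh 2-\sinh s\sinh s'\geq\cosh s.\qedhere
\]
\end{proof}

\subsection{Arithmetic lattices}
Let $E\subset\R$ be a totally real number field other than $\Q$. Let $D$ be a totally definite quaternion algebra over $E$ and $\cO\subset D$ an $\cO_E$-order. On $V=D^{N+1}$, with basis $e_0,\ldots,e_N$, consider
\[
h(x,y)=\sum_{i=0}^N\alpha_i\bar x_iy_i,\qquad\alpha_i\in\cO_E,\quad\alpha_0<0<\alpha_1,\ldots,\alpha_N,
\]
where all $\alpha_i$ are positive under every other embedding of $E$. Then $h$ is anisotropic on $V$ and has signature $(N,1)$ on $V_\R=V\otimes_E\R\cong\mathbb{H}^{N+1}$. In particular, subspaces of $V$ are non-degenerate, so disjoint hyperplanes $Y_v,Y_w$ with $v,w\in V$ are at positive distance. Put $V_\cO=\cO^{N+1}$ and
\[
\Gamma=\{g\in\mathsf{U}(V,h):gV_\cO=V_\cO\},\qquad\Gamma(q)=\{g\in\Gamma:(g-1)V_\cO\subset qV_\cO\}.
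\]
The group $\Gamma$ is a cocompact lattice in $\Sp(N,1)$. By arithmeticity \cite{Cor92,GS92} and the classification of arithmetic lattices (see \cite{EK22}), every cocompact lattice of $\Sp(N,1)$ has a conjugate commensurable with such a $\Gamma$.

Let $\bG$ be the restriction of scalars of $\mathsf{U}(V,h)$ from $E$ to $\Q$. It is simply connected, with $\bG(\C)\cong\Sp_{2N+2}(\C)^{[E:\Q]}$. For positive $v\in V$, let $\bG_v$ and $\Gamma_v$ be the stabilisers of the vector $v$. Then $\bG_v$ is the analogous group for $v^\perp$, and $\Gamma_v$ is a cocompact lattice in $\Sp(N-1,1)$. By Borel's density theorem, finite index subgroups of $\Gamma_v$ are Zariski dense in $\bG_v$. The same holds for $\Gamma_v\cap\Gamma_w$ in $\bG_v\cap\bG_w$ when $Y_v\cap Y_w\neq\emptyset$.

\begin{lemma}\label{lem:gram}
Let $\Phi\subset V_\cO$ be a finite set of positive vectors and let $R>0$. For all large $q$ the following holds. If $v,v'\in\Phi$, $w\in\Gamma(q)v$, $w'\in\Gamma(q)v'$, and $Y_w,Y_{w'}$ meet a common ball of radius $R$, then $h(w,w')=h(v,v')$.
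\end{lemma}

\begin{proof}
The difference $h(w,w')-h(v,v')$ lies in $q\cO$. It is bounded in terms of $\Phi$ and $R$ at every real place of $E$: at the given place by Lemma \ref{lem:geom}(1), and at the others by the Cauchy--Schwarz inequality. As $\cO$ is discrete in $D\otimes_\Q\R$, it vanishes for large $q$.
\end{proof}

\subsection{Superrigidity}
Let $\Lambda$ be a lattice in $\Sp(n,1)$, $n\geq2$. It has property (T), and we use two further facts.
\begin{itemize}
\item[(A)] Every $\psi:\Lambda\to\GL_d(\C)$ is a product $\hat\psi\kappa$ of commuting representations, where $\hat\psi$ is a continuous representation of $\Sp(n,1)$ and $\kappa$ has relatively compact image \cite{Cor92}; see \cite[Theorem 3.7]{FH12} or \cite[Corollary 16.4.1]{WM15}.
\item[(B)] Every representation of $\Lambda$ over a non-Archimedean local field has bounded image \cite{GS92}.
\end{itemize}
In (A), the group $\Lambda$ is Zariski dense in $\Sp(n,1)\times\overline{\kappa(\Lambda)}$, since the factors have no non-trivial common quotient. So $\psi$ is completely reducible. The next consequence is standard (compare \cite{BL00,Kap05}), and we include the deduction.

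\begin{proposition}\label{prop:super}
Let $v\in V$ be positive, let $\Lambda<\Gamma_v$ have finite index, and let $\rho:\Lambda\to\GL_d(k)$ be a representation. If $k$ is a field of positive characteristic, then $\rho$ has finite image. If $k=\C$, then there is a unique algebraic representation of $\bG_v(\C)$ which agrees with $\rho$ on a finite index subgroup of $\Lambda$.
\end{proposition}

\begin{proof}
If an element of a finitely generated field is not zero or a root of unity, then the field embeds in a local field in which this element has absolute value different from $1$ \cite[Lemma 4.1]{Tit72}. In positive characteristic, (B) therefore shows that all eigenvalues in $\rho(\Lambda)$ are roots of unity. So $\rho(\Lambda)$ is a finitely generated linear torsion group, hence finite.

Let $k=\C$. Uniqueness follows from Zariski density. After shrinking $\Lambda$, the Zariski closure $\mathbf{J}$ of the graph of $\rho$ in $\bG_v(\C)\times\GL_d(\C)$ is connected. It is reductive by complete reducibility, and then semisimple by property (T). It surjects onto the simply connected group $\bG_v(\C)$, so it suffices to show that the kernel is finite.

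Otherwise there are a simple adjoint group $\mathbf{S}<\GL(\mathfrak{s})$ and a homomorphism $\psi:\Lambda\to\mathbf{S}$ whose graph is Zariski dense in $\bG_v(\C)\times\mathbf{S}$. Some element of $\psi(\Lambda)$ has an eigenvalue which is not a root of unity, since otherwise the trace would take finitely many values on $\psi(\Lambda)$ and be constant on $\mathbf{S}$. By the first sentence of the proof and (B), we can compose $\psi$ with an automorphism of $\C$ to make it unbounded. The graph stays Zariski dense, because $\Lambda<\bG_v(\Q)$. Write $\psi=\hat\psi\kappa$ as in (A). For $y\in\Sp(N-1,1)$, the identity $\psi(\gamma)\hat\psi(y)\psi(\gamma)^{-1}=\hat\psi(\gamma y\gamma^{-1})$ is algebraic in $(\gamma,\psi(\gamma))$, so it holds on $\{1\}\times\mathbf{S}$. Thus $\mathbf{S}$ centralises the image of $\hat\psi$, and $\hat\psi$ is trivial by Schur's lemma. Then $\psi=\kappa$ is bounded, a contradiction.
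\end{proof}

\subsection{Distorted subgroups with prescribed finiteness properties}

\begin{lemma}\label{lem:fibres}
Let $G_0<\Gamma$ be torsion-free of finite index and let $m\in\{2,\ldots,N-1\}\cup\{\infty\}$. There is a subgroup $F_0<G_0$ fixing $e_N$ such that:
\begin{enumerate}
\item $F_0$ is of type $\cF_{m-1}$ and not $\cF_m$ if $m<\infty$, and is a closed hyperbolic surface group if $m=\infty$;
\item $F_0$ surjects onto $\Z$;
\item every finite index subgroup $F<F_0$ contains a sequence $(f_n)$ with $|f_n|_\Gamma=O(n)$ and $\liminf\frac1n\log|f_n|_F>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=\infty$. The elements of $G_0$ with entries in $E$ which fix $e_4,\ldots,e_N$ form a cocompact lattice in $\mathsf{O}(3,1)$. By \cite{Ago13}, it has a finite index subgroup $M$ with a surjection $\phi:M\to\Z$ whose kernel $F_0$ is a closed orientable hyperbolic surface group.

Let $m<\infty$, and let $E'\subset D$ be a quadratic extension of $E$; it is totally imaginary. The elements of $G_0$ with entries in $E'$ which fix $e_{m+1},\ldots,e_N$ form a torsion-free group, which embeds in $\mathsf{PU}(m,1)$ as a cocompact arithmetic lattice of the simplest type. By \cite[Theorem 1]{LIP24}, it has a finite index subgroup $M$ with a surjection $\phi:M\to\Z$ whose kernel $F_0$ is of type $\cF_{m-1}$ and not $\cF_m$. Since $M$ is a K\"ahler group, $b_1(M)$ is even. So $b_1(M)\geq2$, and $F_0$ surjects onto $\Z$.

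For (3), pick $s\in M$ with $\phi(s)=1$, and pick $a\neq1$ in a finite index characteristic subgroup of $F_0$ contained in $F$. Then $f_n=s^nas^{-n}$ lies in $F$ and $|f_n|_\Gamma=O(n)$. Generate the hyperbolic group $M$ by $s$ and finitely many generators of $F_0$. The stabiliser of $s^{-\infty}\in\partial M$ is cyclic and contains $s$, so $as^{-\infty}\neq s^{-\infty}$. Hence geodesics from $s^{-n}$ to $as^{-n}$ pass boundedly close to $1$, and geodesics from $1$ to $f_n$ pass boundedly close to $s^n$. A path in $F_0$ from $1$ to $f_n$ stays at distance at least $n$ from $s^n$. By \cite[Proposition III.H.1.6]{BH99}, its length is at least exponential in $n$.
\end{proof}

\section{Hyperplane arrangements and extendability of representations}\label{sec:arr}

In this section and the next, $F_0<\Gamma$ is an infinite finitely generated subgroup fixing a positive vector $u\in V$. We write $X_0=Y_u$ and $p=p_u$, and we fix $o\in X_0$.

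Let $\cV\subset V$ be a set of positive vectors, which we call \emph{labels}. Distinct labels $v,v'$ are \emph{adjacent} if $Y_v\cap Y_{v'}\neq\emptyset$. This makes $\cV$ a graph. A \emph{chamber} is a set of $N+1$ pairwise adjacent labels. A \emph{gallery} is a finite sequence of chambers in which consecutive ones share at least three labels.

\begin{proposition}\label{prop:arr}
There are a finite index subgroup $F<F_0$ and an $F$-invariant set of labels $\cV\subset V_\cO$, with finitely many $F$-orbits, such that:
\begin{enumerate}
\item[(V1)] $\dd(Y_v,X_0)>0$ for all $v\in\cV$;
\item[(V2)] every connected set of $N+1$ labels is a basis of $V$;
\item[(V3)] there is a chamber $B$ which is joined by a gallery to $fB$ for every $f\in F$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first arrange (V1) and (V3) with real vectors, and then perturb. Let $U\subset V_\R$ be the set of positive vectors $v$ with $\dd(Y_v,X_0)>0$. These are the positive vectors $x+u\lambda$ with $x\in u^\perp$ negative, so $U$ is open, connected and $F_0$-invariant. Call two vectors \emph{transverse} if they span a positive definite subspace of dimension two. This is an open condition.

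Given $v\in U$, choose a positive $w\perp v$. For small $\epsilon>0$ the vectors $v+j\epsilon w$, $0\leq j\leq N+1$, lie in $U$ and are pairwise transverse. In particular, all vectors near $v$ are transverse to $v+\epsilon w$. So the classes of the equivalence relation on $U$ generated by transversality are open, and there is only one class.

Fix $v_*\in U$. For each $s$ in a finite generating set of $F_0$, join $v_*$ to $sv_*$ by a chain of consecutively transverse vectors of $U$. Replace each vector of the chain by $N+1$ pairwise transverse vectors very close to it. This gives sets
\[
A_*=A_{s,0},\ A_{s,1},\ \ldots,\ A_{s,n_s}=sA_*
\]
in $U$, with $A_*$ independent of $s$, such that $A_{s,j}\cup A_{s,j+1}$ consists of $2N+2$ pairwise transverse vectors.

Let $A$ be the disjoint union of $A_*$ and the $A_{s,j}$ with $0<j<n_s$. Put $I=F_0\times A$, with $F_0$ acting on the left, and define $\nu_0:I\to V_\R$ by $\nu_0(f,a)=fa$. We regard $A_{s,j}$ as the subset $\{1\}\times A_{s,j}$ of $I$ for $j<n_s$, and $A_{s,n_s}$ as $\{s\}\times A_*$. Call the $F_0$-translates of the sets $A_{s,j}\cup A_{s,j+1}$ \emph{blocks}.

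Choose a compact set $U_0\subset U$ containing $A$ in its interior. By Lemma \ref{lem:geom}(3), there is $R_1$ such that $p(Y_v)$ lies within $R_1$ of $o$ for all $v\in U_0$. Call $(f,a),(f',a')\in I$ \emph{close} if $\dd(fo,f'o)\leq2R_1$. Let $\mathcal{S}$ be the family of $(N+1)$-element subsets of $I$ which are connected for this relation. By residual finiteness, there is a finite index normal subgroup $F\lhd F_0$ with $\dd(o,fo)>2NR_1$ for all $f\in F\smallsetminus\{1\}$. Then each $S\in\mathcal{S}$ injects into $F\backslash I$. Both $\mathcal{S}$ and the set of blocks consist of finitely many $F$-orbits.

The $F$-equivariant maps $\nu:I\to V_\R$ form a finite-dimensional real vector space, in which the $V$-valued maps are dense. Consider the conditions:
\begin{itemize}
\item $\nu(f,a)$ lies in the interior of $fU_0$ for all $(f,a)\in I$;
\item $\nu$ sends distinct elements of any block to transverse vectors;
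\item $\nu$ sends each $S\in\mathcal{S}$ to a basis of $V_\R$.
\end{itemize}
The first two are open and hold for $\nu_0$. The third is open and dense, because the values of $\nu$ on any one $S$ can be chosen independently. So some $V$-valued $\nu$ satisfies all three. Let $\cV$ be its image, multiplied by a positive integer so that $\cV\subset V_\cO$.

Property (V1) is clear. If $Y_{\nu(i)}$ meets $Y_{\nu(i')}$, then projecting to $X_0$ shows that $i$ and $i'$ are close. Two close elements lie in a common member of $\mathcal{S}$, since $|A|\geq N+1$. Hence $\nu$ is injective, and (V2) follows. Inside the image of a block we can pass between any two chambers by exchanging one label at a time. So the images of all the sets $\{f\}\times A_*$, $f\in F_0$, are joined by galleries. This gives (V3), with $B$ the image of $\{1\}\times A_*$.
\end{proof}

Fix such $F$, $\cV$ and $B$. For $v\in\cV$, let $x_v\in X_0$ and $y_v\in Y_v$ be the ends of the common perpendicular. They depend $F$-equivariantly on $v$, and a bounded subset of $X$ contains $x_v$ or $y_v$ for only finitely many $v$.

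\begin{lemma}\label{lem:uniform}
There is $C_0$ such that, for all $v,v'\in\cV$ and $y\in Y_v$:
\begin{enumerate}
\item[(a)] $\dd(x_v,y_v)\leq C_0$, $\ \dd(p(y),x_v)\leq C_0$ and $\dd(y,y_v)\leq\dd(y,X_0)+C_0$;
\item[(b)] if $Y_v\cap Y_{v'}\neq\emptyset$, then $\dd(y,Y_v\cap Y_{v'})\leq\dd(y,Y_{v'})+C_0$;
\item[(c)] if $Y_v\cap Y_{v'}=\emptyset$, then $\dd(y,y_v)\leq\dd(y,Y_{v'})+C_0$.
\end{enumerate}
Adjacent labels satisfy $\dd(y_v,y_{v'})\leq4C_0$, so the graph $\cV$ is locally finite.
\end{lemma}

\begin{proof}
There are finitely many orbits of labels, so Lemma \ref{lem:geom}(3) gives (a) with some constant $C$. The pairs with $\dd(x_v,x_{v'})\leq2C+2$ form finitely many orbits, and for them (b) and (c) follow from Lemma \ref{lem:geom}(2),(3). For any other pair, $\dd(p(y),p(y'))\geq2$ for all $y'\in Y_{v'}$. The hyperplanes are then disjoint, and (c) follows from Lemma \ref{lem:geom}(4) and (a). The last claim follows from (a), applied to a point of $Y_v\cap Y_{v'}$.
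\end{proof}

We now glue representations along the arrangement.

\begin{proposition}\label{prop:rigid}
Let $L<\Gamma$ be a finitely generated subgroup containing $F$, such that $L_v=L\cap\Gamma_v$ has finite index in $\Gamma_v$ for every $v\in\cV$. Then $L$ is Zariski dense in $\bG$. Moreover, let $v_0\in B$, let $k$ be any field and let $\rho:L\to\GL_d(k)$ be a representation. There are a representation $\tau:\Gamma\to\GL_d(k)$ and a finite index subgroup $\Lambda<L_{v_0}$ such that
\[
\rho(fcf^{-1})=\tau(fcf^{-1})\qquad\text{for all }f\in F,\ c\in\Lambda.
\]
\end{proposition}

\begin{proof}
Let $\fg$ be the Lie algebra of $\bG$ over $\Q$. It consists of the $D$-linear maps $T:V\to V$ for which the form $h(x,Ty)$ is skew-Hermitian. The Lie algebra of $\bG_v$ is $\fg_v=\{T\in\fg:Tv=0\}$. Let $B'=\{b_0,\ldots,b_N\}$ be a chamber, hence a basis by (V2). For $i\leq j$, let $\fg_{ij}$ consist of those $T$ with $h(b_s,Tb_t)=0$ whenever $\{s,t\}\neq\{i,j\}$. Then
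\begin{equation}\label{eq:decomp}
\fg=\bigoplus_{i\leq j}\fg_{ij},\qquad\fg_{b_l}=\bigoplus_{i\leq j,\ l\notin\{i,j\}}\fg_{ij}.
\end{equation}
In particular, any three of the $\fg_{b_l}$ span $\fg$. This shows that $L$ is Zariski dense.

In positive characteristic, take $\tau$ trivial and $\Lambda=L_{v_0}\cap\ker\rho$, using Proposition \ref{prop:super}. In characteristic zero we may assume that $k$ is finitely generated and contained in $\C$. For $v\in\cV$, let $\tau_v$ be the algebraic representation of $\bG_v(\C)$ which agrees with $\rho$ on a finite index subgroup of $L_v$. If $v,v'$ are adjacent, then $\tau_v$ and $\tau_{v'}$ agree on a finite index subgroup of $\Gamma_v\cap\Gamma_{v'}$. So their derivatives agree on $\fg_v\cap\fg_{v'}$.

For the chamber $B'$, define a $\Q$-linear map $t:\fg\to\mathfrak{gl}_d(\C)$ by letting it equal the derivative of $\tau_{b_l}$ on $\fg_{ij}$, for any $l\notin\{i,j\}$. This does not depend on $l$. By \eqref{eq:decomp}, $t$ restricts to the derivative of $\tau_{b_l}$ on all of $\fg_{b_l}$. Since $N+1\geq5$, any two summands $\fg_{ij}$ and $\fg_{i'j'}$ lie in a common subalgebra $\fg_{b_l}$. Hence $t$ is a homomorphism of Lie algebras. As $\bG$ is simply connected, $t$ integrates to an algebraic representation $\tau_{B'}$ of $\bG(\C)$. It extends $\tau_v$ for all $v\in B'$, and it is determined by any three of these restrictions. Thus $\tau_{B'}$ is constant along galleries, and (V3) gives $\tau_{fB}=\tau_B$ for all $f\in F$.

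Put $\tau=\tau_B$ and let $f\in F$. Since $fL_vf^{-1}=L_{fv}$, uniqueness in Proposition \ref{prop:super} gives $\tau_{fv}(fxf^{-1})=\rho(f)\tau_v(x)\rho(f)^{-1}$ for $x\in\bG_v(\C)$. Let $\Lambda<L_{v_0}$ be a finite index subgroup on which $\rho=\tau_{v_0}$. For $c\in\Lambda$ we obtain
\[
\rho(fcf^{-1})=\rho(f)\tau_{v_0}(c)\rho(f)^{-1}=\tau_{fv_0}(fcf^{-1})=\tau_{fB}(fcf^{-1})=\tau(fcf^{-1}).
\]
Finally, $\tau$ is the only algebraic representation which agrees with $\rho$ on a finite index subgroup of $L_v$ for every $v\in B$. It is therefore invariant under $\mathrm{Aut}(\C/k)$, and $\tau(\Gamma)<\GL_d(k)$.
\end{proof}

\section{A combination theorem for the arrangement}\label{sec:comb}

We keep $F$, $\cV$, $B$ and $C_0$ as above, and construct a group to which Proposition \ref{prop:rigid} applies.

\begin{theorem}\label{thm:comb}
Let $G_0\lhd\Gamma$ be a torsion-free finite index normal subgroup containing $F$. There are a finite index subgroup $\Theta<G_0$ and a finitely generated subgroup $L<G_0$ such that:
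\begin{enumerate}
\item $L$ contains $F$ and $\Lambda_v=\Theta\cap\Gamma_v$ for every $v\in\cV$;
\item there is a retraction $L\to F$ which is trivial on every $\Lambda_v$;
\item $L$ is hyperbolic relative to finitely many subgroups. One of them is $F$, and each is conjugate in $\Gamma$ to a finite index subgroup of $F$.
\end{enumerate}
\end{theorem}

The group $L$ will be the stabiliser of a component of a graph $Z$, built from congruence translates of the arrangement. Each translated hyperplane remembers its label. This is what produces the retraction, and it keeps $L$ from growing to the congruence closure of $F$.

\subsection{The graph $Z$}
Connected sets of $N+1$ labels form finitely many $F$-orbits. By (V2), there is an integer $b\geq1$ such that
\begin{equation}\label{eq:index}
bV_\cO\subset\sum_{v\in S}v\cO\quad\text{for every connected $S\subset\cV$ with $|S|=N+1$}.
\end{equation}
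Let $q$ be a large integer, to be chosen later. Put $\Theta=G_0\cap\Gamma(bq)$, and consider the fibre product
\[
\Delta=\{(\gamma,f)\in G_0\times F:\gamma f^{-1}\in\Theta\}.
\]
We use two kinds of \emph{pieces}, each with a convex \emph{support} in $X$.
\begin{itemize}
\item A \emph{wall} is a pair $(w,v)$ with $v\in\cV$ and $w\in\Theta v$. Its label is $v$ and its support is $Y_w$.
\item A \emph{frame} is an element $g\in\Gamma(q)$. Its support is $gX_0$.
\end{itemize}
Two walls are \emph{linked} if their labels are adjacent. A frame $g$ and a wall $(w,v)$ are linked if $w=gv$. Two frames are never linked. The group $\Delta$ acts on pieces by
\[
(\gamma,f)\cdot(w,v)=(\gamma w,fv),\qquad(\gamma,f)\cdot g=\gamma gf^{-1}.
\]
This action preserves links, and $(\gamma,f)$ moves supports by $\gamma$.

Choose $r_0$ such that $\Gamma o$ is $r_0$-dense in $X$, and put $r_1=2r_0+C_0+1$. The vertices of $Z$ are the pairs $(x,P)$, where $P$ is a piece and $x\in\Gamma o$ is within $r_0$ of its support. Distinct vertices $(x,P)$ and $(x',P')$ span an edge if $\dd(x,x')\leq r_1$ and $P,P'$ are equal or linked. The group $\Delta$ acts on $Z$, and the map $\pi(x,P)=x$ is $r_1$-Lipschitz and equivariant for the first projection. By Lemma \ref{lem:uniform}(a), there is $r_2\geq r_0$, independent of $q$, such that:
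\begin{itemize}
\item[$(*)$] if an edge joins a vertex of a frame $g$ to a vertex of a wall $(gv,v)$, then $\pi$ sends both of its ends within $r_2$ of $gy_v$.
\end{itemize}

Each $\Lambda_v$ acts cocompactly on $Y_v$, so the hyperplanes $Y_w$, $w\in\Theta v$, form a locally finite family. Together with $(*)$ and the local finiteness of $\cV$, this shows that $Z$ is locally finite. Cocompactness also shows that $\Delta$ has finitely many orbits of wall vertices. It acts freely on them: if $(\gamma,f)$ fixes $(x,(w,v))$, then $\gamma$ fixes $x$ and $f$ fixes $x_v$, so both are trivial.

A \emph{route} from $z=(x,P)$ to $z'=(x',P')$ consists of consecutively linked pieces $P=P_1,\ldots,P_s=P'$ and geodesic segments $[\xi_i,\eta_i]$ in their supports, with
\[
\dd(x,\xi_1)\leq r_0,\qquad\dd(\eta_i,\xi_{i+1})\leq C_0,\qquad\dd(\eta_s,x')\leq r_0.
\]
Subdividing the segments into parts of length at most one, and choosing nearby points of $\Gamma o$, gives a path in $Z$ through these pieces. Hence
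\begin{equation}\label{eq:route}
\dd_Z(z,z')\leq\sum_{i=1}^s\dd(\xi_i,\eta_i)+2s+1.
\end{equation}
In particular, each piece spans a connected subgraph of $Z$, and these subgraphs are uniformly quasi-isometrically embedded.

\subsection{From local to global}

\begin{lemma}\label{lem:local}
There is $K\geq1$ such that, for every $R\geq1$ and all large $q$, the following holds. If $\dd_Z(z,z')\leq R$, then
\[
\dd_Z(z,z')\leq K\dd(\pi z,\pi z')+K.
\]
If moreover $z$ and $z'$ both belong to frames, then they belong to the same frame.
\end{lemma}

\begin{proof}
Take a path of length at most $R$ from $z$ to $z'$. If it meets no wall, then it stays in one frame, and \eqref{eq:route} applies with $s=1$. So assume that the set $S$ of labels of the walls it meets is non-empty.

\emph{Step 1: the pieces met by the path are a copy of part of the arrangement.}
Translating by some $(f,f)\in\Delta$, we may assume that $S$ meets a fixed finite set of orbit representatives of $\cV$. Suppose that walls with labels $v$ and $v'$ follow one another along the path. Either $v,v'$ are adjacent, and $\dd(y_v,y_{v'})\leq4C_0$, or the walls are separated by a stretch in one frame, and $\dd(y_v,y_{v'})\leq Rr_1+2r_2$ by $(*)$. Hence $S$ lies in a finite set $\Phi\subset\cV$ depending only on $R$. We may assume $B\subset\Phi$.

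Let $\mathcal{M}$ consist of the walls met by the path and of the pairs $(gv,v)$, where $v\in B$ and $g$ is a frame met by the path. Every $(w,v)\in\mathcal{M}$ has $v\in\Phi$ and $w\in\Gamma(q)v$. By $(*)$, it also satisfies
\[
\dd(\pi z,Y_w)\leq Rr_1+r_2+\mathrm{diam}\{y_{v'}:v'\in\Phi\}.
\]
For $q$ large in terms of $R$, Lemma \ref{lem:gram} gives $h(w,w')=h(v,v')$ for all $(w,v),(w',v')\in\mathcal{M}$. Since $h$ is anisotropic, every linear relation among the vectors $v$ then holds among the corresponding vectors $w$. So $v\mapsto w$ defines an isometry between subspaces of $V$. By Witt's theorem, there is $g_0\in\mathsf{U}(V,h)$ with $w=g_0v$ for all $(w,v)\in\mathcal{M}$.

Thus every wall met has the form $(g_0v,v)$. Every frame met agrees with $g_0$ on the basis $B$, and so equals $g_0$. This proves the last assertion.

\emph{Step 2: either $g_0$ is a frame, or $S$ is connected and $|S|\leq N$.}
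If the path meets a frame, we are done. Otherwise $S$ is connected. Suppose that $|S|\geq N+1$, and choose a connected subset $S'$ of size $N+1$. For $v\in S'$ we have $(g_0-1)v\in bqV_\cO$. By \eqref{eq:index}, $(g_0-1)V_\cO\subset qV_\cO$. As a $\Q$-linear map $g_0$ has determinant one, so $g_0\in\Gamma(q)$.

\emph{Step 3: a short route.}
Choose points $g_0y$ and $g_0y'$ in the supports of the pieces of $z$ and $z'$, within $r_0$ of $\pi z$ and $\pi z'$. Put $\ell=\dd(y,y')$. If the two pieces coincide, one segment is a route. In the remaining cases we list segments whose images under $g_0$ form a route, using Lemma \ref{lem:uniform}.
\begin{itemize}
\item One piece is the frame $g_0$ and the other is a wall with label $v$, say with $y\in Y_v$. Use $[y,y_v]$ and $[x_v,y']$. By (a), $\dd(y,y_v)\leq\ell+C_0$.
\item The pieces are walls with adjacent labels $v,v'$. By (b), there is $y''\in Y_v\cap Y_{v'}$ with $\dd(y,y'')\leq\ell+C_0$. Use $[y,y'']$ and $[y'',y']$.
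\item The pieces are walls with distinct non-adjacent labels $v,v'$. By (c), $\dd(y,y_v)$ and $\dd(y',y_{v'})$ are at most $\ell+C_0$. If $g_0$ is a frame, then it is linked to both walls, and we use $[y,y_v]$, $[x_v,x_{v'}]$ and $[y_{v'},y']$. If not, Step 2 gives consecutively adjacent labels $v=v_1,\ldots,v_s=v'$ in $S$ with $s\leq N$. By (b), there are $t_i\in Y_{v_i}\cap Y_{v_{i+1}}$ with $\dd(t_i,y_{v_i})\leq5C_0$. Use $[y,t_1],[t_1,t_2],\ldots,[t_{s-1},y']$.
\end{itemize}
In each case there are at most $N$ segments. Their total length is at most $3\ell$ plus a constant depending only on $N$ and $C_0$. Since $\ell\leq\dd(\pi z,\pi z')+2r_0$, the lemma follows from \eqref{eq:route}.
\end{proof}

The constants $K$ and $r_1$ do not depend on $R$ or $q$. We apply the local-to-global principle for quasi-geodesics in the hyperbolic space $X$ \cite[Chapitre 3, Th\'eor\`eme 1.4]{CDP90}. It gives $R_0$ and $K'$, depending only on $K$, $r_1$ and $X$, such that if the conclusion of Lemma \ref{lem:local} holds for some $R\geq R_0$, then
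\begin{equation}\label{eq:global}
\dd_Z(z,z')\leq K'\dd(\pi z,\pi z')+K'\quad\text{for all $z,z'$ in the same component of $Z$}.
\end{equation}
We now fix $R\geq\max\{R_0,K'(2r_0+2)\}$, and then fix $q$ as in Lemma \ref{lem:local}.

Let $Z_0$ be the component of $Z$ containing the frame $1$. By \eqref{eq:global}, $Z_0$ is quasi-isometrically embedded in $X$, so it is hyperbolic. Moreover,
\begin{equation}\label{eq:sep}
\dd(gX_0,g'X_0)>1\quad\text{for distinct frames $g,g'$ of $Z_0$}.
\end{equation}
Indeed, otherwise \eqref{eq:global} would give vertices of $g$ and $g'$ at distance at most $R$ in $Z$, contradicting Lemma \ref{lem:local}.

\subsection{Proof of Theorem \ref{thm:comb}}
Let $L$ be the stabiliser of $Z_0$ in $\Delta$. It contains $(f,f)$ for $f\in F$, since these elements fix the frame $1$. Each wall $(v,v)$ is joined to this frame by an edge, because $\dd(x_v,y_v)\leq C_0$. So $L$ also contains $\Lambda_v\times\{1\}$, which fixes that wall.

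The first projection is injective on $L$. Indeed, an element $(1,f)\in L$ preserves each fibre of $\pi|_{Z_0}$, and these fibres are finite by \eqref{eq:global} and local finiteness. So a power of $(1,f)$ fixes a wall vertex and is trivial, whence $f=1$. We identify $L$ with its image in $G_0$. Then (1) holds, and the second projection is the retraction in (2).

For (3), let $\hat Z$ be the simplicial graph obtained from $Z_0$ by collapsing the subgraph of each frame to a vertex. These subgraphs are uniformly quasiconvex in $Z_0$, and $\hat Z$ is quasi-isometric to the graph obtained by coning them off. So $\hat Z$ is hyperbolic \cite[Proposition 2.6]{KR14}. Every edge of $\hat Z$ has a wall vertex as an end. Wall vertices have finite valence and trivial stabilisers, and they form finitely many $L$-orbits. Hence there are finitely many orbits of edges, and edge stabilisers are finite. The stabiliser of a frame $g$ of $Z_0$ is
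\[
\{(gfg^{-1},f):f\in F,\ gfg^{-1}f^{-1}\in\Theta\}.
\]
The elements $f$ which occur form a subgroup containing $F\cap\Theta$, and for $g=1$ all of $F$ occurs.

It remains to show that $\hat Z$ is fine. Consider an embedded circuit of length $n$ through a given edge, and list its wall vertices cyclically as $z_1,\ldots,z_s$. Consecutive ones are adjacent in $Z_0$ or are separated by one frame vertex. Suppose that $z_i$ and $z_{i+1}$ are separated by the frame $g$, and let $p_g$ be the projection to $gX_0$. By \eqref{eq:sep} and Lemma \ref{lem:geom}(3), the set $p_g(g'X_0)$ has diameter at most $C_1=2\,\mathrm{arcosh}(\coth1)$ for every other frame $g'$ of $Z_0$. Go from $z_{i+1}$ to $z_i$ the other way round the circuit, which avoids $g$. Each step from one wall vertex to the next moves $p_g\circ\pi$ by at most $2(r_0+r_1)+C_1$. Both $\pi z_i$ and $\pi z_{i+1}$ are within $r_0+r_1$ of $gX_0$. Thus $\dd(\pi z_i,\pi z_{i+1})=O(n)$, and so $\dd_Z(z_i,z_{i+1})=O(n)$ by \eqref{eq:global}.

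All the $z_i$ therefore lie in a ball of radius $O(n^2)$ in the locally finite graph $Z_0$, centred at an end of the given edge. Each frame vertex of the circuit is a neighbour of some $z_i$. So there are only finitely many such circuits. This proves (3), and with it that $L$ is finitely generated.\qed

\section{Subgroups of hyperbolic groups without QI-representations}\label{sec:proofs}

Let $G<\Sp(N,1)$ be a cocompact lattice. After conjugation it is commensurable with a group $\Gamma$ as in Section \ref{sec:background}. Fix a torsion-free finite index normal subgroup $G_0\lhd\Gamma$ contained in $G$.

\begin{proof}[Proof of Theorem \ref{thm:engine}]
Replace $F_0$ by $F_0\cap G_0$. Its fixed subspace in $V_\R$ is defined over $E$ and contains a positive vector, so it contains a positive vector $u\in V$. Let $F$, $\cV$ and $B$ be given by Proposition \ref{prop:arr}, and let $L$ be given by Theorem \ref{thm:comb}. Then (1) holds.

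Fix $v_0\in B$. The retraction shows that $\Lambda_{v_0}\cap F=\{1\}$ and that $F$ is undistorted in $L$. By Proposition \ref{prop:relhyp}(3), there is $C_2$ with
\begin{equation}\label{eq:lower}
|f|_F\leq C_2\big(|fcf^{-1}|_L+|c|_L\big)\qquad\text{for all }f\in F,\ c\in\Lambda_{v_0}\smallsetminus\{1\}.
\end{equation}
Let $\rho:L\to\GL_d(k)$ be a representation over a local field. Take $\tau$ and $\Lambda$ from Proposition \ref{prop:rigid}; we may assume $\Lambda<\Lambda_{v_0}$. Applying \eqref{eq:upper} to the representation $\tau$ of $\Gamma$ gives
\begin{equation}\label{eq:small}
\big\|\mu(\rho(fcf^{-1}))\big\|\leq C_\tau\big(2|f|_\Gamma+|c|_\Gamma\big)\qquad\text{for all }f\in F,\ c\in\Lambda.
\end{equation}
Suppose that $\rho$ is a quasi-isometric embedding, and fix $c\in\Lambda\smallsetminus\{1\}$. Then \eqref{eq:lower} and \eqref{eq:small} bound $|f|_F$ linearly in terms of $|f|_\Gamma$. So $F$, and hence $F_0$, is undistorted in $G$. This proves (2).
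\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply the preceding construction to the group $F_0$ of Lemma \ref{lem:fibres}. Assertion (1) follows from Proposition \ref{prop:relhyp}(1),(2).

For (2), let $f_n\in F$ be as in Lemma \ref{lem:fibres}(3), and fix $c\in\Lambda_{v_0}\smallsetminus\{1\}$. Let $j_n$ be the largest factorial not exceeding $n$, and set
\[
w_n=f_nc^{j_n}f_n^{-1}.
\]
Since $|c^{j_n}|_L=O(n)$, inequality \eqref{eq:lower} gives $\liminf\frac1n\log|w_n|_L>0$. Given $\rho$, the element $c^{j_n}$ lies in the finite index subgroup $\Lambda$ for all large $n$. By \eqref{eq:small},
\[
\|\mu(\rho(w_n))\|=O(n)=O(\log|w_n|_L).
\]

For (3), the retraction and Lemma \ref{lem:fibres}(2) give a non-trivial homomorphism $\chi:L\to\R_{>0}$. Let $\iota:L\to\Sp_{2N+2}(\C)$ be the inclusion. Its image is Zariski dense by Proposition \ref{prop:rigid}, so $\rho=\chi\cdot\iota$ is irreducible. We have $\det\rho=\chi^{2N+2}$. Hence $\rho(g)=1$ forces $\chi(g)=1$ and then $g=1$, so $\rho$ is faithful. Moreover $\det\rho$ has infinite image, whereas $G$ has finite abelianisation by property (T). So $\rho$ does not extend to $G$.
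\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:anosov}]
Take $N=4$, $E=\Q(\sqrt2)$, $G=\Gamma$ and $m=\infty$. The group $\Gamma$ acts faithfully on $V_\cO\cong\Z^{40}$. An Anosov representation of $L$ would be a quasi-isometric embedding \cite{GW12}. Its composition with the adjoint representation would then contradict Theorem \ref{thm:main}(2).
\end{proof}

We finish with three remarks on the scope of these results.

\begin{rmk}\label{rmk:sharp}
For the groups just constructed, the inclusion $L<\GL_{2N+2}(\C)$ satisfies $\log|g|_L=O(\|\mu(g)\|+1)$ for all $g\in L\smallsetminus\{1\}$. So the logarithm in Theorem \ref{thm:main}(2) cannot be improved for them. To see this, fix a finite set $T$ of representatives for the $L$-orbits of wall vertices of $Z_0$, and let $z\in T$. By \eqref{eq:global}, a geodesic from $z$ to $gz$ has length $n=O(\|\mu(g)\|+1)$. Write its successive wall vertices as $g_it_i$ with $t_i\in T$. Each $g_i^{-1}g_{i+1}$ either lies in a fixed finite set, or equals $aa'$, where $a'$ lies in a fixed finite set, $a$ lies in one of finitely many frame stabilisers, and $|a|_\Gamma=O(n)$. These stabilisers are at most exponentially distorted in $\Gamma$, because the group $M=F_0\rtimes\Z$ of Lemma \ref{lem:fibres} is undistorted. Hence $|g|_L\leq e^{O(n)}$.
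\end{rmk}

\begin{rmk}
The sequence $(w_n)$ does not depend on the representation or on the field. So $L$ also has no quasi-isometrically embedded representation into a finite product $\prod_i\GL_{d_i}(k_i)$, even when the local fields $k_i$ are different.
\end{rmk}

\begin{rmk}
Our groups are discrete in $\Sp(N,1)$. They therefore do not answer the question of Tholozan and Tsouvalas \cite{TT} whether some linear hyperbolic group has no discrete faithful representation into any real linear group. They also contain infinite subgroups with property (T). We do not know whether, for large $m$, the ambient group in Theorem \ref{thm:main} can be replaced by a cubulated hyperbolic group.
\end{rmk}

\end{document}
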